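\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}

\DeclareMathOperator{\Norm}{Norm}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\lcm}{lcm}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\fI}{{\mathfrak I}}
\newcommand{\fJ}{{\mathfrak J}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}

\begin{document}

\title[Erd\H{o}s--Selfridge curves over number fields]{Erd\H{o}s--Selfridge superelliptic curves\\ over arbitrary number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $F$ be any number field, of degree $D$, and let $k$ be large in terms of $D$. We prove that
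$$
x(x+1)\cdots(x+k-1)=y^\ell
$$
has no solution in $F$ with $y\ne 0$, for all primes $\ell>k^{CD}$ outside an exceptional set. Here $C$ is absolute, and the exceptional set depends only on $F$ and has $O(\exp((\log\log t)^5))$ elements up to $t$. A similar statement holds for every split polynomial with many roots and few bad primes. The proof is unconditional and does not use modularity.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}

By a theorem of Erd\H{o}s and Selfridge \cite{ES}, the equation
\begin{equation}\label{main-eq}
x(x+1)\cdots(x+k-1)=y^\ell
\end{equation}
cannot be solved in positive integers once $k,\ell\ge 2$. When $k\ge 5$ and $\ell\ge 2$ are fixed, it defines a curve of genus at least two. Faltings' theorem \cite{Fa} then leaves finitely many solutions in any number field, but gives no control as $\ell$ varies.

For integral points such control exists in great generality: Schinzel and Tijdeman \cite{ST} bounded the exponent in $f(x)=y^\ell$ in terms of the polynomial $f$. One expects an analogue for rational points, and it follows from the $abc$ conjecture over any number field. Bennett and Siksek \cite{BS1} established it for \eqref{main-eq} over $\Q$, showing that a rational solution with $y\neq 0$ and $\ell$ prime has $\log\ell<3^k$. They later treated long products of terms in arithmetic progression \cite{BS2}. Das and Pratt \cite{DP} lowered the first bound, Pratt \cite{Pr1,Pr2} dealt with small exponents, and Xu \cite{Xu} has now found all solutions of \eqref{main-eq} over $\Q$ when $k$ is large.

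Each of these results on large exponents rests on Frey curves, modularity and level lowering. Much of that machinery survives over totally real fields (see \cite{FS}). Over a general number field it depends on open conjectures from the Langlands programme (see \cite{SS}). For such a field we know of no earlier result excluding solutions with $y\ne0$ for even one $k$ and infinitely many primes $\ell$. Local arguments cannot do this, because of the points with $y=0$.

In this paper we bound the exponent over every number field. We fall short of a complete analogue of \cite{BS1} in that $k$ must be large and a very thin set of primes must be put aside. Let $F$ be a number field of degree $D$, with ring of integers $\OO_F$. Call a prime $\ell$ \emph{exceptional} for $F$ if $\ell\le|\disc F|$, or $\ell$ divides the class number of $F$, or
\begin{equation}\label{exc}
\dim_{\F_\ell} K_{2n}(\OO_F)\otimes\F_\ell>2^n \quad\text{for some } 1\le n\le\log\log\ell .
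\end{equation}
The groups $K_{2n}(\OO_F)$ are finite. We shall see in Section~\ref{sec:thms} that known bounds for their orders give
\begin{equation}\label{count}
\#\{\ell\le t:\ \ell \text{ is exceptional for } F\}=O_F\big(\exp((\log\log t)^5)\big).
\end{equation}
In the following theorems $C$ is an effectively computable absolute constant.

\begin{thm}\label{thm1}
Let $F$ be a number field of degree $D$, let $k\ge\exp(CD^2)$, and let $\ell$ be a prime which is not exceptional for $F$. If \eqref{main-eq} has a solution with $x,y\in F$ and $y\ne0$, then $\ell\le k^{CD}$.
\end{thm}

What matters about the left side of \eqref{main-eq} is that it has many more roots than bad primes. Write $h$ for the absolute logarithmic height. Let $\alpha_1,\dots,\alpha_k\in F$ be distinct, and let $S$ be a finite set of places of $F$, containing the infinite ones, such that the $\alpha_i$ are $S$-integers and their differences are $S$-units. Define $H$ by
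\[
\log H=\log k+h(1:\alpha_1:\dots:\alpha_k).
\]

\begin{thm}\label{thm2}
Suppose that $k\ge CD\,|S|$. Let $b$ be an $S$-unit and let $\ell$ be a prime which is not exceptional for $F$. If $x,y\in F$ satisfy
\begin{equation}\label{gen-eq}
b\,(x-\alpha_1)\cdots(x-\alpha_k)=y^\ell,
\end{equation}
then either $y$ is zero or a root of unity, or else $\ell\le (H+h(b))^{CD}$.
\end{thm}

Equation \eqref{gen-eq} may have a solution with $y=1$, valid for every $\ell$. Such solutions are a familiar obstacle to the modular method, but they cause no difficulty here. We also obtain a version of the main result of \cite{BS2}.

\begin{thm}\label{thm3}
Let $F$, $k$ and $\ell$ be as in Theorem~\ref{thm1}. If $n,d,y\in\OO_F$, with $n$ and $d$ coprime and $dy\ne0$, satisfy
\[
n(n+d)\cdots(n+(k-1)d)=y^\ell ,
\]
then $\log\ell\le CDk$.
\end{thm}

The idea of the proof is as follows. Take a cover of the line on which $x$ lifts to a rational point $P$, and on which all points above $\infty$ are rational. At each prime in the denominator of $x$, the point $P$ meets one of the points above $\infty$. The Hodge index theorem forces these intersections to be spread very evenly. But the denominator is essentially an $\ell$-th power, so they come in large indivisible pieces. Covers of very large degree, taken from a Golod--Shafarevich tower, turn this conflict into a bound for $h(x)$ which is polynomial in $\ell$. An average over cyclic covers then reduces the bound to $\sqrt\ell$.

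The use of the Hodge index theorem to separate rational points goes back to Mumford \cite{Mu}. We apply it with the Green functions of discs, following Bost \cite{Bo} and Bost and Chambert-Loir \cite{BCL}. Infinite towers of curves in which a point splits completely were studied by Frey, Kani and V\"olklein \cite{FKV}. Keller and Pagano \cite{KP} have recently built Golod--Shafarevich towers over arithmetic surfaces, exploiting a similar scarcity of bad primes. Our comparison of a fundamental group with Galois cohomology, weight by weight, is in the spirit of Kim \cite{Ki}.

\section{An Inequality for Covers of the Line}

All three theorems will be deduced from one height bound.

\begin{prop}\label{prop}
There is an effectively computable absolute constant $C_0$ with the following property. Let $\alpha_1,\dots,\alpha_k$, $S$ and $H$ be as above, with $k\ge C_0D|S|$. Let $\ell>H^{C_0D}$ be a prime which is not exceptional for $F$. If $x\in F\setminus\{\alpha_1,\dots,\alpha_k\}$ satisfies
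\begin{equation}\label{div}
\ell\mid\ord_v(x-\alpha_i)\qquad\text{for all $i$ and all $v\notin S$},
\end{equation}
then $h(x)\le\sqrt\ell$.
\end{prop}

Until the end of Section~\ref{sec:prop} we assume these hypotheses, write $h=h(x)$, and suppose that $h>\sqrt\ell$. Let $\Sigma$ be the union of $S$ and the places above $\ell$, and put
\[
L=F(\zeta_\ell),\qquad s=3|S|,\qquad m=C_1s .
\]
Here $C_1$ is a large absolute integer constant, and $C_0$ is large in terms of $C_1$. Implied constants are absolute and independent of both. As $|S|\ge D/2$, we have $D\le s$ and $|\Sigma|\le s$. Also $m<k$ and $\ell>k^{C_0}$. Since $\ell$ is unramified in $F$, the $\ell$-adic cyclotomic character of $F$ is surjective, and $[L:F]=\ell-1$.

For a place $v$ of $F$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value, and put $n_v=[F_v:\Q_v]/D$. Thus $h=\sum_v n_v\log^+|x|_v$. We use the same normalisation for places $u$ of $L$. Put $\rho_v=\max(1,|\alpha_1|_v,\dots,|\alpha_k|_v)$. Then $\rho_v=1$ for $v\notin S$. We also have $\rho_v=1$ for $v\mid\ell$, as otherwise $H^D\ge\ell$.

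Let $Y$ be a smooth, projective, geometrically connected curve over $L$, and let $X:Y\to\PP^1$ have degree $N$. We call this cover \emph{admissible of length $\nu$} if
\begin{enumerate}
\item[(a)] it is unramified outside a non-empty set $B\subseteq\{\alpha_1,\dots,\alpha_k\}$;
\item[(b)] the points $O_1,\dots,O_N$ above $\infty$ are $L$-rational, and so is some point $P$ above $x$;
\item[(c)] the group of its geometric Galois closure has a normal series of length $\nu$ whose quotients are elementary abelian $\ell$-groups.
\end{enumerate}
Discs at a place $v$ are taken over a completed algebraic closure of $F_v$.

\begin{lem}\label{lem:split}
Consider an open disc in $\PP^1$, at a place $v$, which does not meet $B$. If $v\nmid\ell$, an admissible cover splits completely over this disc. If $v\mid\ell$, it does so once the radius has been multiplied by $\ell^{-2\nu}$.
\end{lem}
\begin{proof}
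This is clear if $v$ is infinite. Otherwise we pass to the Galois closure and reduce, by induction on $\nu$, to a cyclic \'etale cover of degree $\ell$ of the disc. Over a slightly smaller closed disc $|z|\le r$, this is given by an $\ell$-th root of an invertible function $g$ with $g(0)=1$. Such a function satisfies $|g(z)-1|<|z|/r$ for $z\ne0$. The binomial series for $g^{1/\ell}$ therefore converges for $|z|\le r$ if $v\nmid\ell$, and for $|z|\le r\ell^{-2}$ if $v\mid\ell$.
\end{proof}

Fix a rational number $0<\kappa\le2\nu$ such that the cover splits over $|X|>\ell^\kappa$ at all places above $\ell$. By the lemma, $\kappa=2\nu$ is always allowed. Define
\[
R_v=\begin{cases}
\rho_v & \text{if $v$ is finite and $v\nmid\ell$},\\
\ell^\kappa & \text{if $v\mid \ell$},\\
2\rho_v & \text{if $v$ is infinite and $|x|_v>4\rho_v$},\\
6\rho_v & \text{if $v$ is infinite and $|x|_v\le4\rho_v$},
\end{cases}
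\]
and
\[
\lambda=\sum_v n_v\log R_v,\qquad a_v=n_v\log^+\frac{|x|_v}{R_v},\qquad a=\sum_v a_v .
\]
These depend on the cover only through $\kappa$, and
\begin{equation}\label{lambda}
\log 2\le\lambda\le\log H+\kappa\log\ell,\qquad h-\lambda\le a\le h .
\end{equation}
For a place $u$ of $L$ above $v$, put $R_u=R_v$. The part of $Y$ where $|X|_u>R_u$ is a disjoint union of $N$ discs, one around each $O_j$. If $|x|_u>R_u$, then $P$ lies in one of them, say the one around $O_{j(u)}$. Set
\[
\mu_j=\sum_{u\,:\,j(u)=j}n_u\log\frac{|x|_u}{R_u},\qquad\text{so that}\qquad \sum_{j=1}^N\mu_j=a .
\]

\begin{lem}\label{lem:hodge}
For an admissible cover with $\nu\log\ell\le h$, we have
\[
\sum_{j=1}^N\Big(\mu_j-\frac aN\Big)^2\le 10\,|B|\,h\,\lambda .
\]
\end{lem}
\begin{proof}
Let $r_u$ be $\min_{\alpha\in B}|x-\alpha|_u$, multiplied by $1/4$ if $u$ is infinite and by $\ell^{-2\nu}$ if $u\mid\ell$. By Lemma~\ref{lem:split}, $X$ maps a neighbourhood of $P$ isomorphically onto the disc $|X-x|_u<r_u$. Put $M=-\sum_u n_u\log r_u$. Then
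\begin{equation}\label{M}
M\le\sum_{\alpha\in B}h(x-\alpha)+\log4+2\nu\log\ell\le(2|B|+3)h .
\end{equation}

Each point $Q\in\{P,O_1,\dots,O_N\}$ now has a disc around it at every place $u$. Define
\[
g_{P,u}=\log\frac{r_u}{|X-x|_u},\qquad g_{O_j,u}=\log\frac{|X|_u}{R_u}
\]
on the respective discs, and extend these functions by zero to the rest of the complex or Berkovich curve. They are the Green functions of an adelic metric on $\OO(Q)$, which we denote by $\widehat Q$ (compare \cite{BCL}). For almost all $u$ the disc is the residue disc of $Q$ on a smooth model. At every finite place the metric is a model metric, after a finite extension of $L$ if necessary. At infinite places it is a uniform limit of smooth semipositive metrics. Thus $\widehat Q$ is integrable.

The curvature $\omega_{Q,u}$ is the uniform probability measure on the boundary circle of the disc if $u$ is infinite, and the unit mass at its boundary point if $u$ is finite. Intersection numbers, divided by $[L:\Q]$, are given by (see \cite{CLT})
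\[
\widehat Q\cdot\widehat Q'=h_{\widehat Q'}(Q)+\sum_u n_u\int g_{Q,u}\,d\omega_{Q',u} .
\]
Here $h_{\widehat Q'}(Q)=\sum_un_ug_{Q',u}(Q)$ if $Q\neq Q'$. If $Q=Q'$, it is $\sum_un_u(g_{Q,u}+\log|z|_u)(Q)$, where $z$ is a uniformiser at $Q$. Since $g_{Q,u}$ vanishes on the boundary of its disc, and the discs around the $O_j$ are disjoint, we find that
\[
\widehat P^{\,2}=-M,\qquad \widehat O_j^{\,2}=-\lambda,\qquad \widehat O_i\cdot\widehat O_j=0\quad(i\ne j).
\]

By the choice of radii, the closure of the disc around $P$ lies in $|X|_u>R_u$ if $|x|_u>R_u$, and in $|X|_u\le R_u$ otherwise. On this closure $g_{O_j,u}$ is therefore harmonic if $u$ is infinite, and constant if $u$ is finite. Hence $\int g_{O_j,u}\,d\omega_{P,u}=g_{O_j,u}(P)$. As $g_{P,u}(O_j)=0$, it follows that $\widehat O_j\cdot\widehat P=\mu_j$.

The Hodge index theorem of Faltings and Hriljac, in the adelic form of \cite{YZ}, says that an integrable adelic line bundle of degree zero on $Y$ has self-intersection at most $0$. So, for real numbers $c_j$ with $\sum c_j=-1$,
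\[
\Big(\widehat P+\sum_j c_j\widehat O_j\Big)^2=-M+2\sum_j c_j\mu_j-\lambda\sum_j c_j^2\le0 .
\]
Taking $c_j=\lambda^{-1}\big(\mu_j-(a+\lambda)/N\big)$ gives $\sum\mu_j^2\le\lambda M+(a+\lambda)^2/N$. Therefore
\[
\sum_j(\mu_j-a/N)^2\le\lambda(M+2a+\lambda).
\]
The lemma follows from \eqref{M}, since $a\le h$ and $\lambda\le3h$.
\end{proof}

We shall play this against the size of the individual $a_v$. If $v\notin\Sigma$ and $a_v>0$, then $\ord_v(x)=\ord_v(x-\alpha_1)$ is a negative multiple of $\ell$, by \eqref{div}. Thus
\begin{equation}\label{atom}
a_v\ge\frac{\ell}{D}\log\Norm(v)\qquad(v\notin\Sigma,\ a_v>0).
\end{equation}

\begin{lem}\label{lem:atoms}
If $h>\ell^{10}$ and $\lambda\le h/4$, then $\sum_v a_v^2\ge \ell h\log h/(6D)$.
\end{lem}
\begin{proof}
Put $A=\ell\log h/(3D)$. By \eqref{atom}, a place with $0<a_v<A$ lies in $\Sigma$ or has norm less than $h^{1/3}$. Such places contribute at most $(s+Dh^{1/3})A\le h/4$ to $a$. Since $a\ge3h/4$, the places with $a_v\ge A$ contribute at least $h/2$.
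\end{proof}

\section{A Tower of Covers Split at Infinity}

The aim of this section is to construct admissible covers of large degree and small length.

\begin{lem}\label{lem:tower}
For each $n\ge1$ there is an admissible cover $Y_n$ of length $\lceil\log_2(n+1)\rceil$, with $B=\{\alpha_1,\dots,\alpha_{m+1}\}$, such that the degrees $N_n$ satisfy
\[
N_3\ge\ell^{m^3/16}\qquad\text{and}\qquad N_{T^2}\ge\ell^T\quad\text{for all integers } T\ge1 .
\]
\end{lem}

We need two preliminary results. Let $\GG$ be the Galois group of the maximal extension of $F$ unramified outside $\Sigma$, and put
\[
d_n=\dim H^1(\GG,\F_\ell(n)),\qquad n_0=\lceil\log\log\ell\rceil\ge3 .
\]

\begin{lem}\label{lem:coh}
We have
\begin{enumerate}
\item[(i)] $\dim H^1(\GG,\Q_\ell(n))\le s$ for all $n\ge1$;
\item[(ii)] $d_n\le(2s)^n$ for $1\le n\le n_0$;
\item[(iii)] $d_1+\dots+d_{\ell-1}\le\ell^2$.
\end{enumerate}
\end{lem}
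\begin{proof}
For $n=1$, parts (i) and (ii) follow from Kummer theory and the unit theorem, as $\ell$ does not divide the class number. Let $n\ge2$. In both parts $H^0$ vanishes. By Tate's Euler characteristic formula \cite[Chapter VIII]{NSW}, $\dim H^1$ then exceeds $\dim H^2$ by at most the number of infinite places.

Let $\OO_\Sigma$ be the ring of $\Sigma$-integers. By Soul\'e \cite{So1} and Dwyer and Friedlander \cite{DF}, $K_{2n-2}(\OO_\Sigma)\otimes\Z_\ell$ maps onto $H^2(\GG,\Z_\ell(n))$. The latter maps onto $H^2(\GG,\F_\ell(n))$, since $\GG$ has $\ell$-cohomological dimension at most $2$. In the exact localisation sequence
\[
K_{2n-2}(\OO_F)\to K_{2n-2}(\OO_\Sigma)\to\bigoplus_{v\in\Sigma,\ v\nmid\infty}K_{2n-3}(\OO_F/v),
\]
the first group is finite and each summand on the right is finite cyclic. Hence $H^2(\GG,\Q_\ell(n))=0$, which gives (i). If $n\le n_0$, then $n-1\le\log\log\ell$. As \eqref{exc} fails, we get $d_n\le2^{n-1}+|\Sigma|$, which gives (ii).

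The sum in (iii) is $\dim H^1(\GG_L,\mu_\ell)$, where $\GG_L$ is the subgroup of $\GG$ fixing $L$. By Kummer theory, it is at most $\ell s$ plus the $\ell$-rank of the class group of $L$. Minkowski's bound shows that the logarithm of the class number of $L$ is $O(\log|\disc L|)$, and $|\disc L|\le|\disc F|^{\ell}\ell^{D\ell}\le\ell^{2D\ell}$. The sum is thus $O(\ell s)$.
\end{proof}

For a finitely generated pro-$\ell$ group $G$, let $\fI$ be the augmentation ideal of $\F_\ell[[G]]$, and let $G_{(n)}=\{g: g-1\in\fI^n\}$ be the Zassenhaus filtration. This filtration is preserved by surjections, and $G_{(n)}/G_{(2n)}$ is elementary abelian. For these facts, and for Jennings' theorem used below, see \cite[Chapters 11 and 12]{DDMS}. The next lemma is the inequality of Golod and Shafarevich \cite{GS}, adapted to a coset space. The way we use it was suggested by the weighted Schreier formula of \cite{EJ}.

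\begin{lem}\label{lem:GS}
Let $\Pi$ be a free pro-$\ell$ group of rank $m$. Let $G$ be its quotient by a family of relators $r$, each having an assigned degree $\deg r\ge1$ with $r\in\Pi_{(\deg r)}$. Let $U$ be the closed subgroup generated by $g_1,\dots,g_t\in G$, where $t\ge0$. Let $\delta_n$ be the codimension in $\F_\ell[[G]]$ of the left ideal generated by $\fI^{n+1}$ and the $g_i-1$. Suppose that $\theta\ge1$ and $n_1\ge0$ satisfy
\[
\frac m\theta-\sum_r\theta^{-\deg r}\ge\frac54\qquad\text{and}\qquad\delta_{n_1}\ge4t\,\theta^{n_1}.
\]
Then $[G:UG_{(n+1)}]\ge\delta_n\ge\theta^n$ for all $n\ge n_1$.
\end{lem}
\begin{proof}
The first inequality holds because coset representatives span the quotient of dimension $\delta_n$.

For the second, work in $\Lambda=\F_\ell[[\Pi]]$, a ring of non-commutative power series in $Z_1,\dots,Z_m$ with augmentation ideal $\fI=\bigoplus Z_i\Lambda$. Lift the $g_i$ to $\Pi$. Let $\fJ_n\subseteq\Lambda$ be the preimage of the left ideal in the statement, with $\fJ_n=\Lambda$ and $\delta_n=0$ for $n<0$. For $n\ge1$, the space $\fI\fJ_{n-1}=\bigoplus Z_i\fJ_{n-1}$ has codimension $m\delta_{n-1}$ in $\fI$. The quotient $\fJ_n/\fI\fJ_{n-1}$ is spanned by the $g_i-1$ and the elements $(r-1)\xi$ with $\xi\in\Lambda$. Moreover $(r-1)\fJ_{n-\deg r}\subseteq\fI\fJ_{n-1}$. Hence
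\[
\delta_n\ge m\delta_{n-1}-\sum_r\delta_{n-\deg r}-t .
\]
Put $\epsilon_n=\delta_n\theta^{-n}$. If $\epsilon_{n-1}=\max_{j<n}\epsilon_j$ and $\epsilon_{n-1}\ge4t$, this gives $\epsilon_n\ge\frac54\epsilon_{n-1}-t\ge\epsilon_{n-1}$. Choose $n_2\le n_1$ with $\epsilon_{n_2}$ maximal. By induction $\epsilon_n\ge\epsilon_{n_2}\ge\epsilon_0=1$ for all $n\ge n_2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tower}]
Let $\Omega$ be the maximal pro-$\ell$ extension of $\overline F(X)$ unramified outside $B$, embedded in $\overline F((1/X))$. Its Galois group $\Pi$ is free pro-$\ell$ of rank $m$. The group $G_F=\Gal(\overline F/F)$ acts on $\Omega$ through the coefficients of Laurent series, so that $\Gal(\Omega/F(X))=\Pi\rtimes G_F$. We have $\Pi^{\mathrm{ab}}\cong\Z_\ell(1)^m$. The points of $B\cup\{\infty\}$ stay distinct modulo each $v\notin\Sigma$. By Grothendieck's specialisation theorem \cite[Expos\'e XIII]{SGA}, the action of $G_F$ on $\Pi$ therefore factors through $\GG$.

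\medskip
\noindent\emph{Step 1: splitting the fibre above $\infty$.}
Let $\Gamma$ be the image of $\GG$ in $\Aut\Pi$. Let $\Pi=\Pi_1\supset\Pi_2\supset\cdots$ be the lower central series, and let $\Gamma_n$ be the subgroup of $\Gamma$ acting trivially on $\Pi/\Pi_{n+1}$. The cyclotomic character identifies $\Gamma/\Gamma_1$ with $\Z_\ell^\times$. Choose $\phi\in\Gamma$ mapping to $1+\ell$. The group $\Gamma_n/\Gamma_{n+1}$ embeds equivariantly in $\Hom(\Pi^{\mathrm{ab}},\Pi_{n+1}/\Pi_{n+2})$, so it is isomorphic to $\Z_\ell(n)^{\gamma_n}$ for some $\gamma_n$. We claim that
\begin{equation}\label{gamma}
\gamma_n\le(2s)^n .
\end{equation}

The argument is that of Hain and Matsumoto \cite{HM}. The $\Q_\ell$-Lie algebra of $\Gamma_1/\Gamma_{n+1}$ is nilpotent. It is graded by the eigenvalues $(1+\ell)^j$ of $\phi$, and its part of degree $n$ has dimension $\gamma_n$. Its abelianisation is a sum of modules $\Q_\ell(j)$ with $j\ge1$, and $\Q_\ell(j)$ occurs at most $\dim\Hom_\Gamma(\Gamma_1,\Q_\ell(j))$ times. The cohomology of $\Gamma/\Gamma_1$ with coefficients in $\Q_\ell(j)$ vanishes, so
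\[
\Hom_\Gamma(\Gamma_1,\Q_\ell(j))=H^1(\Gamma,\Q_\ell(j))\subseteq H^1(\GG,\Q_\ell(j)).
\]
By Lemma~\ref{lem:coh}(i), the Lie algebra has at most $s$ generators in each degree. There are at most $s(s+1)^{n-1}$ words of degree $n$ in these generators, and \eqref{gamma} follows.

The image of $G_L$ in $\Gamma$ is topologically generated by $\phi$ together with $\gamma_n$ elements of $\Gamma_n$ for each $n\ge1$. Let $G^0$ be the quotient of $\Pi$ by the following relators:
\begin{itemize}
\item $\sigma(g)g^{-1}$, where $\sigma$ is one of these generators and $g$ is one of $m$ free generators of $\Pi$;
\item the $\ell$-th power of a generator of inertia at each point of $B$.
\end{itemize}
We give degree $2$ to the $2m+1$ relators coming from $\phi$ and from inertia, and degree $n+1$ to the $m\gamma_n$ relators coming from $\Gamma_n$.

The group $G^0$ is the largest quotient of $\Pi$ on which $G_L$ acts trivially and in which inertia has exponent dividing $\ell$. Hence $\Delta=\Gal(L/F)$ acts on it. The quotient $G^0\rtimes\Delta$ of $\Pi\rtimes G_F$ cuts out a field $\Omega^0\subset L((1/X))$ with $\Gal(\Omega^0/L(X))=G^0$. This field is regular over $L$, and the place $\infty$ of $L(X)$ splits completely in it.

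\medskip
\noindent\emph{Step 2: the fibre above $x$.}
Choose a place of $\Omega^0$ above $X=x$. Its decomposition group gives a homomorphism $\tau:G_F\to G^0\rtimes\Delta$ which lifts $G_F\to\Delta$.

We claim that $\tau$ is unramified at each $v\notin\Sigma$, by the argument of \cite[Section 3]{DG}. Take a finite Galois subextension of $\Omega^0/L(X)$. It is split at $\infty$, so by the specialisation theorem it extends to a cover of $\PP^1$ over the strict henselisation at $v$, \'etale outside the sections $X=\alpha_i$ and tame along them. By Abhyankar's lemma it is given near such a section by $z^e=X-\alpha_i$, with $e\mid\ell$. Thus \eqref{div} shows that the fibre above $x$ is unramified, as claimed.

Put $U^0=\tau(G_L)\subseteq G^0$. Conjugation by $\tau(G_F)$ makes the Frattini quotient of $U^0$ into a $\Delta$-module $V=\bigoplus_{n=1}^{\ell-1}V_n$, where $V_n$ is a sum of copies of $\F_\ell(n)$. As $\tau$ factors through $\GG$, we have $\dim V_n\le d_n$. The group $G^0_{(j)}/G^0_{(j+1)}$ embeds in $\fI^j/\fI^{j+1}$, which is a sum of copies of $\F_\ell(j)$. So the composition factors of $U^0/(U^0\cap G^0_{(n)})$ are all of the form $\F_\ell(j)$ with $1\le j<n$. It follows that the image of $U^0\cap G^0_{(n)}$ in $V$ contains $V_n$. Consequently $U^0$ has a generating set made up of at most $d_n$ elements of $G^0_{(n)}$ for each $1\le n\le\ell-1$.

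For $n\le n_0$, impose these elements as further relators of degree $n$. Call the resulting quotient $G$, and let $U$ be the image of $U^0$ in $G$. By Lemma~\ref{lem:coh}(iii),
\begin{equation}\label{U}
U\subseteq G_{(n_0+1)},\qquad U\text{ is generated by at most }\ell^2\text{ elements}.
\end{equation}
Let $Y_n$ be the cover corresponding to the open subgroup $UG_{(n+1)}$ of $G$. It satisfies (a). It satisfies (b) because this subgroup contains the decomposition group $U$. The series $G_{(1)}\supseteq G_{(2)}\supseteq G_{(4)}\supseteq\cdots$ gives (c), with $\nu=\lceil\log_2(n+1)\rceil$. The degree $N_n=[G:UG_{(n+1)}]$ is non-decreasing in $n$.

\medskip
\noindent\emph{Step 3: the degrees.}
Let $\theta\ge m/20$. By \eqref{gamma} and Lemma~\ref{lem:coh}(ii), the relators of $G$ satisfy
\begin{equation}\label{rel}
\sum_r\theta^{-\deg r}\le\frac{2m+1}{\theta^2}+\Big(\frac m\theta+1\Big)\sum_{n\ge1}\Big(\frac{2s}{\theta}\Big)^n\le\frac14 ,
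\end{equation}
since $C_1$ is large. We first deduce that
\begin{equation}\label{graded}
\dim G_{(n)}/G_{(n+1)}\ge\tfrac12(m/2)^n\qquad(n\ge1).
\end{equation}
If this fails for some $n$, add a basis of $G_{(n)}/G_{(n+1)}$ as relators of degree $n$. We obtain a group $G'$ with $G'_{(n)}=G'_{(n+1)}$. By \eqref{rel}, Lemma~\ref{lem:GS} applies to $G'$ with $\theta=m/2$ and $t=n_1=0$. So the graded algebra $\bigoplus\fI^j/\fI^{j+1}$ of $G'$ grows exponentially. But this algebra is generated by $m$ elements of degree one, all of whose Lie brackets of length $n$ vanish. By the Poincar\'e--Birkhoff--Witt theorem it grows polynomially. This contradiction proves \eqref{graded}.

From \eqref{U} and \eqref{graded} we get $N_n\ge\ell^{(m/2)^n/2}$ for $n\le n_0$. Taking $n=3$ gives the bound for $N_3$. Taking $n=\min(T,n_0)$ gives $N_{T^2}\ge\ell^T$ whenever $T\le(\log\ell)^2$.

For larger $T$ we apply Lemma~\ref{lem:GS} to $G$ and $U$, with
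\[
\theta=m/20,\qquad q=\lceil3\log\ell\rceil,\qquad n_1=qn_0 .
\]
Let $z_1,\dots,z_c$ be a basis of $G_{(n_0)}/G_{(n_0+1)}$. By Jennings' theorem, the products of $q$ distinct elements $z_i-1$ are linearly independent in $\F_\ell[G/G_{(n_0+1)}]/\fI^{n_1+1}$. By \eqref{U}, this space has dimension at most $\delta_{n_1}$. Using \eqref{graded} and $10^{n_0}\ge(\log\ell)^2$, we obtain
\[
\delta_{n_1}\ge\binom cq\ge\Big(\frac{10^{n_0}}{2q}\Big)^q\theta^{n_1}\ge\ell^3\theta^{n_1}\ge4\ell^2\theta^{n_1}.
\]
Hence $N_n\ge\theta^n$ for all $n\ge n_1$. If $T>(\log\ell)^2$, then $T^2\ge n_1$ and $N_{T^2}\ge\theta^{T^2}\ge\ell^T$.
\end{proof}

\section{Proof of Proposition~\ref{prop}}\label{sec:prop}

Put $T=\lceil\log h/\log\ell\rceil\ge1$, so that $h\le\ell^T$. We begin by bounding $T$.

\begin{lem}\label{lem:T}
We have $T\le k/8$.
\end{lem}
\begin{proof}
We may assume that $h>\ell^{10}$. Take the cover $Y_n$ of Lemma~\ref{lem:tower}, with $n=3$ if $2T\le m^3/16$ and with $n=4T^2$ otherwise. In both cases $N\ge\ell^{2T}\ge h^2$. The length is $\nu=2$ in the first case, and $\nu\ll\log T$ in the second. Take $\kappa=2\nu$. Then $\lambda\le3\nu\log\ell\ll\log h$, so Lemmas~\ref{lem:hodge} and~\ref{lem:atoms} apply. The first gives
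\[
\sum_j\mu_j^2\le10(m+1)h\lambda+\frac{a^2}N\ll m\nu h\log\ell .
\]
There are fewer than $\ell$ places of $L$ above each place of $F$. By Cauchy's inequality and Lemma~\ref{lem:atoms},
\[
\sum_j\mu_j^2\ge\sum_u\Big(n_u\log^+\frac{|x|_u}{R_u}\Big)^2\ge\frac1\ell\sum_va_v^2\ge\frac{h\log h}{6D}.
\]
Hence $T\ll Dm\nu$. In the second case this gives $T\ll m^2\log T$, which contradicts $T>m^3/32$ when $C_1$ is large. So $\nu=2$ and $T\ll C_1D|S|$. The lemma follows from $k\ge C_0D|S|$.
\end{proof}

We now turn to cyclic covers, chosen so that $\kappa$ can be taken very small. Let $J=\lfloor k/(4D)\rfloor$. Let $E$ be the space of vectors $e\in\F_\ell^k$ such that
\[
\prod_{i=1}^k(x-\alpha_i)^{e_i}\in F^{\times\ell}\qquad\text{and}\qquad\sum_{i=1}^ke_i\alpha_i^j\equiv0\pmod\ell\quad(0\le j<J).
\]
The congruences make sense because the $\alpha_i$ are integral above $\ell$, and they impose at most $DJ\le k/4$ linear conditions. By \eqref{div} and our assumption on the class number, each $x-\alpha_i$ is an $S$-unit times an $\ell$-th power. So the first requirement imposes at most $|S|$ conditions, and
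\begin{equation}\label{dimE}
\dim E\ge k/2 .
\end{equation}

Lift $e\in E$ to a vector of integers with sum zero, and put $p_j=\sum_ie_i\alpha_i^j$. Define
\[
\varphi_e(X)=\prod_{i=1}^k(X-\alpha_i)^{e_i},\qquad
\psi_e(X)=\prod_{i=1}^k\Big(1-\frac{\alpha_i}X\Big)^{e_i/\ell}=\exp\Big(-\sum_{j\ge1}\frac{p_j}{\ell jX^j}\Big).
\]
Thus $\psi_e$ is a power series in $1/X$ with $\psi_e^\ell=\varphi_e$.

Take $\kappa=2/J$. We claim that $\psi_e$ converges for $|X|_v>R_v$ at every place $v$. For $v\nmid\ell$ this follows from the binomial series. Let $v\mid\ell$ and $|X|_v>\ell^{2/J}$. If $j<J$, then $|p_j|_v\le\ell^{-1}$, and the $j$-th term in the exponential has absolute value at most $\ell^{-2/J}$. If $j\ge J$, then $\ord_\ell(j)\le j/\ell\le j/(2J)$, and the term has absolute value at most $\ell^{1-3j/(2J)}\le\ell^{-1/2}$. Both bounds are smaller than $\ell^{-1/(\ell-1)}$, which proves the claim.

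For this $\kappa$, inequality \eqref{lambda} gives
\begin{equation}\label{lambda2}
\lambda\le\log H+\frac{16D}k\log\ell\le\log\ell\le\frac h4 .
\end{equation}

Let $w_e$ be the unique $\ell$-th root of $\varphi_e(x)$ in $F$. For each place $v$ with $a_v>0$, put
\[
\chi_v(e)=w_e/\psi_e(x)\in\mu_\ell(F_v),
\]
where the series is summed in $F_v$. This is multiplicative in the lift of $e$, and equals $1$ when the lift is divisible by $\ell$. So $\chi_v$ is a well-defined character of $E$. Define
\[
Z(e)=\sum_{v\,:\,\chi_v(e)=1}a_v-\frac a\ell .
\]

Let $e\ne0$. The curve $W^\ell=\varphi_e(X)$, with the point $P=(x,w_e)$, is an admissible cover of degree $\ell$ and length $1$. By the claim, it splits over $|X|_v>R_v$ into the sheets $W=\zeta_\ell^j\psi_e(X)$. The point $P$ lies on the sheet $W=\psi_e(X)$ precisely when $\chi_v(e)=1$. So $Z(e)$ is one of the differences $\mu_j-a/N$ in Lemma~\ref{lem:hodge}, and
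\begin{equation}\label{Z}
Z(e)^2\le10kh\lambda\qquad(e\in E,\ e\ne0).
\end{equation}

Next we show that
\begin{equation}\label{squares}
\sum_va_v^2\gg\frac{\ell hT\log\ell}D .
\end{equation}
If $h>\ell^{10}$, this is Lemma~\ref{lem:atoms}. Otherwise $T\le10$. By \eqref{dimE}, we can choose $e\ne0$ in the kernel of every $\chi_v$ with $v\in\Sigma$. Since $h>\sqrt\ell$, inequality \eqref{Z} gives $|Z(e)|\le h/10$. The places with $\chi_v(e)\ne1$ therefore contribute $a-a/\ell-Z(e)\ge h/2$ to $a$. Each of them lies outside $\Sigma$ and has $\mu_\ell\subset F_v$, so has norm greater than $\ell$. By \eqref{atom} they all satisfy $a_v\ge\ell\log\ell/D$, and \eqref{squares} follows.

Finally we estimate a high moment of $Z$, in analogy with the lower bounds for small-bias sample spaces (see \cite{AGHP}). Let $q=\lfloor k/(4T)\rfloor$. By Lemma~\ref{lem:T} we have $q\ge k/(8T)$. Also $Z(0)^{2q}\le h^{2q}\le\ell^{k/2}\le|E|$. With \eqref{Z}, this gives
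\begin{equation}\label{upper}
\frac1{|E|}\sum_{e\in E}Z(e)^{2q}\le(10kh\lambda)^q+1\le(20kh\lambda)^q .
\end{equation}
Let $\xi_v$ be a complex character of $E$ with the same kernel as $\chi_v$. Then
\[
Z(e)=\sum_v\sum_{c=1}^{\ell-1}\frac{a_v}\ell\,\xi_v(e)^c .
\]
Expand $Z^{2q}=Z^q\,\overline Z{}^q$ as a sum over two $q$-tuples of pairs $(v,c)$, and average over $E$. Every term has non-negative average. Keep only those terms in which the first tuple has distinct values of $c$ and the second tuple is a permutation of the first. As $q\le\ell/2$ and $q!\ge(q/3)^q$, we obtain
\[
\frac1{|E|}\sum_{e\in E}Z(e)^{2q}\ge q!\,(\ell-1)\cdots(\ell-q)\Big(\sum_v\frac{a_v^2}{\ell^2}\Big)^q\ge\Big(\frac q{6\ell}\sum_va_v^2\Big)^q .
\]
Comparison with \eqref{upper} gives $q\sum a_v^2\le120\,\ell kh\lambda$. By \eqref{squares}, \eqref{lambda2} and $qT\ge k/8$, it follows that
\[
\log\ell\ll D\lambda\le D\log H+\frac{16D^2}k\log\ell\le\frac{33}{C_0}\log\ell .
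\]
In the last step we used $\ell>H^{C_0D}$ and $k\ge C_0D|S|\ge C_0D^2/2$. This is a contradiction when $C_0$ is large, and Proposition~\ref{prop} is proved.

\section{Proofs of Theorems~\ref{thm1}, \ref{thm2} and \ref{thm3}}\label{sec:thms}

We take $C=10C_0$, and first prove Theorem~\ref{thm2} with $C_0$ in place of $C$. Suppose that \eqref{gen-eq} holds with $y\ne0$ and $\ell>(H+h(b))^{C_0D}$. Let $v\notin S$. If $x$ is integral at $v$, then at most one factor $x-\alpha_i$ is a non-unit, and its valuation is $\ell\ord_v(y)$. Otherwise every factor has valuation $\ord_v(x)$, and $k\ord_v(x)=\ell\ord_v(y)$ with $\ell>k$. In both cases \eqref{div} holds. Proposition~\ref{prop} now gives
\[
\ell\,h(y)\le h(b)+k\big(\sqrt\ell+\log H\big),
\]
so that $h(y)\le\ell^{-1/3}\le2^{-C_0D/3}$. By Dobrowolski \cite{Do}, a non-zero element of $F$ which is not a root of unity has height $\gg D^{-2}$. Hence $y$ is a root of unity.

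For the other two theorems, let $S$ consist of the infinite places and the places above the primes less than $k$. Then $|S|\le3Dk/\log k$. As $\log k\ge CD^2$, we have $k-1\ge C_0D|S|$.

In Theorem~\ref{thm1} we have $b=1$ and $H\le k^2$. If $\ell>k^{CD}$, then $y$ is a root of unity, by what we have just shown. So $x$ is an algebraic integer and every $x+i$ is a unit. The polynomial $\Norm_{F/\Q}(x+X)^2-1$ has degree $2D$, and it then has $k>2D$ roots. This is impossible.

In Theorem~\ref{thm3}, take $x=d/n$ and $\alpha_i=-1/i$ for $1\le i\le k-1$. Then
\[
x-\alpha_i=\frac{n+id}{in},\qquad \log H\le\log k+\log\lcm(1,\dots,k)\le2k .
\]
A place outside $S$ divides at most one term of the progression, so \eqref{div} holds. If $\log\ell>CDk$, Proposition~\ref{prop} gives $h(d/n)\le\sqrt\ell$. Since $n$ and $d$ are coprime,
\[
\ell\log|\Norm_{F/\Q}(y)|\le Dk\big(h(d/n)+\log k\big)<\ell\log2 .
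\]
Thus $y$ is a unit, and so is every $n+id$. The polynomial $\Norm_{F/\Q}(n+Xd)^2-1$ has degree $2D$ and $k>2D$ roots, which is again impossible.

It remains to justify \eqref{count}. We use the bound of Soul\'e \cite{So2}, in the form given by Bayer-Fluckiger, Emery and Houriet \cite{BEH}. It provides a constant $c=c(F)$ such that, for $n\ge2$, the part of the order of $K_n(\OO_F)_{\mathrm{tors}}$ composed of primes greater than $cn$ has logarithm at most $\exp(cn^4\log n)$. (The case $F=\Q$ follows from the case $F=\Q(\sqrt{-1})$ by transfer.) Summing over even $n\le2\log\log t$, we see that $O_F(\exp((\log\log t)^5))$ primes $\ell\le t$ satisfy \eqref{exc}. The other exceptional primes are finite in number.

\section{Concluding remark}

We have not shown that there are only finitely many exceptional primes. Condition \eqref{exc} enters only through Lemma~\ref{lem:coh}(ii), and it forces $\log|K_{2n}(\OO_F)|>2^n\log\ell>5^n$. So the exceptional set is finite for any field $F$ such that
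$$
\log|K_{2n}(\OO_F)|\le5^n\qquad\text{for all large } n .
$$
For such a field, our theorems bound all prime exponents.

\end{document}
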